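\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\evensidemargin\oddsidemargin
\numberwithin{equation}{section}

\newtheorem*{THEO}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}[Cor]{Proposition}
\theoremstyle{definition}
\newtheorem*{Rem}{Remark}
\newtheorem*{Frem}{Final Remark}

\def\a{\alpha}
\def\eps{\varepsilon}
\def\EE{\mathbb{E}}
\def\pb{\mathbb{P}}
\def\rl{\mathbb{R}}
\def\LL{\mathcal{L}}
\def\Un{\mathbf{1}}
\def\elaw{\stackrel{d}{=}}
\def\Vol{\operatorname{Vol}}
\newcommand{\sca}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Brunn--Minkowski inequalities for stable measures]
{Brunn--Minkowski inequalities for symmetric stable measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every symmetric $\a$-stable measure is shown to be jointly log-concave under
dilations and Minkowski sums of symmetric convex sets. This contains the (B)
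inequality, whose range $1<\a<2$ was left open by Eskenazis, Nayar and Tkocz,
and it implies the dimensional Brunn--Minkowski inequality with the optimal
exponent. The proof combines a multiplicative factorization with a one-sided
form of Pr\'ekopa's theorem. As an application, we obtain the Brunn--Minkowski
inequality for the principal eigenvalue of the fractional Laplacian on
symmetric convex bodies, for every order and in every dimension.
\end{abstract}

\maketitle

\section{A joint log-concavity property}

Let $\mu$ be a symmetric $\a$-stable probability measure on $\rl^n$
($0<\a\le 2$), with Fourier transform $e^{-\psi}$, where
\begin{equation}\label{psi}
\psi(\xi)\;=\;\int_{S^{n-1}}|\sca{\xi}{v}|^\a\,\sigma(dv)
\end{equation}
and the spectral measure $\sigma$ is finite. Throughout, $K$ and $L$ are
non-empty compact convex sets, symmetric about the origin, and
$K_q=(1-q)K+qL$ for $q\in[0,1]$. We are interested in the two properties
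\begin{equation}\tag{B}
t\;\mapsto\;\mu(e^tK)\quad\mbox{is log-concave on $\rl$}
\end{equation}
and
\begin{equation}\tag{BM}
\mu(K_q)^{1/n}\;\ge\;(1-q)\,\mu(K)^{1/n}\,+\,q\,\mu(L)^{1/n}.
\end{equation}
In the Gaussian case $\a=2$, the first one was a question of Banaszczyk,
answered by Cordero-Erausquin, Fradelizi and Maurey \cite{CFM}. The second one
originates with Gardner and Zvavitch \cite{GZ} and was proved by Eskenazis and
Moschidis \cite{EM}. For even log-concave measures, both are consequences of
the logarithmic Brunn--Minkowski inequality formulated in \cite{BLYZ} - see
\cite{Sa,LMNZ}. These implications do not apply to stable measures with
$\a<2$, which have heavy tails and are not log-concave.

Two results are available for such measures. Eskenazis, Nayar and Tkocz
\cite{ENT} proved (B) for products of one-dimensional symmetric stable laws
with $\a\le1$, and also for the densities $\exp(-\sum|x_i|^\a)$ with $\a\le1$.
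In both cases they left the range $1<\a<2$ open. Cordero-Erausquin and Rotem
\cite{CR} proved (B) and (BM) for the densities $e^{-w(|x|)}$ with $w$
increasing and $w(e^t)$ convex, a class which includes the isotropic stable
laws with $\a\le 1$.

The threshold $\a=1$ is explained by Bochner's identity. If $X$ is a real
random variable with Fourier transform $e^{-|\xi|^\a}$, then
\begin{equation}\label{Bochner}
X\;\elaw\;\sqrt{2Z}\,\times\,G,
\end{equation}
where $G$ is standard Gaussian and $Z$ is an independent positive stable
variable with $\EE[e^{-\lambda Z}]=e^{-\lambda^{\a/2}}$. The argument of
\cite{ENT} needs $\log Z$ to have a log-concave density, and for $\a<2$ this
happens if and only if $\a\le1$, by \cite{Si2}. The same obstruction had
appeared in Simon's study \cite{Si1} of stable hitting times. There, a passage
time is written as an independent product with a positive stable factor, and
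its shape is studied on the logarithmic scale by means of multiplicative strong
unimodality and Pr\'ekopa's theorem. We take up this scheme and add one
observation. The function against which the stable factor is integrated is
\emph{monotone}, and in this situation only the distribution function of
$\log Z$ has to be log-concave. That weaker property holds for every $\a$.

Let us say that $f:\rl^n\times\rl^k\to[0,\infty)$ is \emph{admissible} if it is
bounded, upper semicontinuous and log-concave, and if $f(-x,y)=f(x,y)$ for all
$x,y$.

\begin{THEO}
For every symmetric stable measure $\mu$ on $\rl^n$ and every admissible $f$,
the function
\begin{equation}\label{Fun}
(t,y)\;\mapsto\;\int_{\rl^n} f(e^{-t}x,y)\,\mu(dx)
\end{equation}
is log-concave on $\rl\times\rl^k$. In particular, for all $s,t\in\rl$ and
$q\in[0,1]$,
\begin{equation}\label{Main}
\mu\big(e^{(1-q)s+qt}K_q\big)\;\ge\;\mu(e^sK)^{1-q}\,\mu(e^tL)^q.
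\end{equation}
If $\mu$ is a product of one-dimensional symmetric stable laws, then
\eqref{Fun} is log-concave on $\rl^n\times\rl^k$, with the notation
$e^{-t}x=(e^{-t_1}x_1,\dots,e^{-t_n}x_n)$.
\end{THEO}

\noindent
{\em Proof}: The inequality \eqref{Main} is the first assertion applied to the
indicator of the compact convex set $\{(x,q):\,0\le q\le1,\ x\in K_q\}$. We
will use repeatedly Pr\'ekopa's theorem \cite{P}, which states that the
marginals of a log-concave function are log-concave, and the fact that
log-concavity is preserved by pointwise limits.

Call an admissible function \emph{regular} if it has the form $e^{-W}$, where
$W$ is smooth and has bounded derivatives of orders one and two. Every
admissible $f\not\equiv0$ is the pointwise limit of a uniformly bounded
sequence of regular functions. Indeed, $W=-\log f$ is convex, lower
semicontinuous and bounded from below, so it is the increasing limit of the
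convex $j$-Lipschitz functions $W_j(z)=\inf_{z'}\{W(z')+j|z-z'|\}$. These are
even in $x$, and it remains to convolve $W_j$ with a radial mollifier supported
in a ball of radius $j^{-2}$. By dominated convergence we may therefore suppose
$f$ regular whenever this is convenient. We now proceed in four steps.

\medskip

\noindent
{\bf Step 1.} {\em If $v_1,\dots,v_m$ span $\rl^n$ and $f$ is admissible, then
$$I(u,y)\;=\;\int_{\rl^n}f(x,y)\,
\exp\Big(-\frac12\sum_{i=1}^m e^{u_i}\sca{x}{v_i}^2\Big)\,dx$$
is log-concave on $\rl^m\times\rl^k$.}

\smallskip

We use the $L^2$ method of \cite{CFM}, where the case without the variable $y$
is treated. For a single dilation parameter, a Pr\'ekopa-type principle of this
kind is due to Cordero-Erausquin and Eskenazis \cite{CE}.

Suppose $f$ regular, and restrict $I$ to a line $r\mapsto(u+ra,y+r\eta)$. We
must show that $(\log I)''\le0$ at $r=0$. After replacing $v_i$ by
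$e^{u_i/2}v_i$ and making a linear change of the variable $x$, we may assume
that $u=0$ and $\sum_i\sca{x}{v_i}^2=|x|^2$. Then
$I(r)=\int e^{-\Phi(x,r)}dx$, with
$$\Phi(x,r)\;=\;W(x,r)\,+\,\frac12\sum_{i=1}^m e^{ra_i}\sca{x}{v_i}^2,$$
where $W$ is jointly convex and even in $x$. From now on everything is
evaluated at $r=0$, and $\nabla$ acts on $x$. Let $\rho$ be the probability
measure with density proportional to $e^{-\Phi}$, and set
$g=\partial_r\Phi-\int\partial_r\Phi\,d\rho$. This is an even centred element
of $L^2(\rho)$, and differentiation under the integral gives
$$(\log I)''(0)\;=\;\int g^2\,d\rho\;-\;\int\partial_r^2\Phi\,d\rho.$$

Introduce the operator $\LL=\Delta-\sca{\nabla\Phi}{\nabla}$. Let
$\varphi\in C_c^\infty(\rl^n)$ be even and put $w=\nabla\varphi$. Integration
by parts gives
$$\int g\,\LL\varphi\,d\rho=-\int\sca{\nabla g}{w}\,d\rho,\qquad
\int(\LL\varphi)^2d\rho=\int\big(\|\nabla^2\varphi\|_{\rm HS}^2
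+\sca{\nabla^2\Phi\,w}{w}\big)\,d\rho.$$
Since $\nabla^2\Phi\ge{\rm Id}$, the Brascamp--Lieb inequality \cite{BL} yields
${\rm Var}_\rho(h)\le\int|\nabla h|^2d\rho$ for $h\in C_c^\infty(\rl^n)$. The
coordinates of $w$ are odd, hence centred, so that
$\int\|\nabla^2\varphi\|^2_{\rm HS}\,d\rho\ge\int|w|^2d\rho$. Expanding
$(g+\LL\varphi)^2$, we deduce
$$(\log I)''(0)\;\le\;\int(g+\LL\varphi)^2d\rho\;-\;\int R\,d\rho,$$
where
\begin{align*}
R\;&=\;\partial_r^2\Phi-2\sca{\nabla\partial_r\Phi}{w}
+\sca{\nabla^2\Phi\,w}{w}+|w|^2\\
&=\;\Big(\partial_r^2W-2\sca{\nabla\partial_rW}{w}+\sca{\nabla^2W\,w}{w}\Big)
\,+\,\frac12\sum_{i=1}^m\big(a_i\sca{x}{v_i}-2\sca{w}{v_i}\big)^2.
\end{align*}
The first bracket is the full Hessian of $W$ evaluated at the vector $(w,-1)$.
Hence $R\ge0$.

It remains to make $\int(g+\LL\varphi)^2d\rho$ arbitrarily small. Suppose that
$h\in L^2(\rho)$ is orthogonal to $\LL(C_c^\infty)$. By elliptic regularity $h$
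is smooth and $\LL h=0$, whence
$\int|\nabla(\theta h)|^2d\rho=\int h^2|\nabla\theta|^2d\rho$ for every
$\theta\in C_c^\infty$. Taking $\theta(x)=\theta_0(x/j)$ with $\theta_0=1$ near
the origin and letting $j\to\infty$, we see that $h$ is constant. Thus $-g$ is
an $L^2(\rho)$-limit of functions $\LL\varphi_j$. Because $g$ and $\Phi$ are
even, each $\varphi_j$ can be replaced by its even part. This completes Step 1.

\medskip

\noindent
{\bf Step 2.} {\em Let $U_1,\dots,U_m$ be independent real random variables with
log-concave distribution functions. Let $H(u,y)$ be a bounded log-concave Borel
function on $\rl^m\times\rl^k$ which is non-increasing in each $u_i$. Then
$y\mapsto\EE[H(U,y)]$ is log-concave.}

\smallskip

Integration in one variable $u_i$ preserves boundedness, measurability and the
monotonicity in the other variables. By induction it is hence enough to treat
$m=1$. Let $F$ be the distribution function of $U$. The set
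$A(z,y)=\{u:\,H(u,y)>e^z\}$ is either empty or an interval unbounded from
below, so that
$$\pi(z,y)\;:=\;\pb[U\in A(z,y)]\;=\;\sup_{u\in A(z,y)}F(u),$$
with $\sup\emptyset=0$. Take $u_j\in A(z_j,y_j)$ for $j=0,1$, and let
$(u_q,z_q,y_q)$ be the convex combination with weights $1-q$ and $q$. The
log-concavity of $H$ gives $u_q\in A(z_q,y_q)$, and therefore
$$\pi(z_q,y_q)\;\ge\;F(u_q)\;\ge\;F(u_0)^{1-q}F(u_1)^q.$$
Taking the supremum over $u_0$ and $u_1$ shows that $\pi$ is log-concave. Since
$\EE[H(U,y)]=\int_\rl e^z\pi(z,y)\,dz$, Pr\'ekopa's theorem concludes Step 2.

\medskip

\noindent
{\bf Step 3.} {\em Let $Z$ be positive and self-decomposable, that is
$$\EE[e^{-\lambda Z}]\;=\;\exp\Big(-b\lambda-\int_0^\infty(1-e^{-\lambda x})\,
\frac{\kappa(x)}{x}\,dx\Big),\qquad\lambda\ge0,$$
with $b\ge0$ and $\kappa$ non-negative and non-increasing. Then
$u\mapsto\pb[Z\le e^u]$ is log-concave.}

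\smallskip

This conclusion is preserved under convergence in law. Indeed, the three-point
inequality passes to the limit at continuity points, and it extends to all
points by right-continuity. Approximating $\kappa$ from below, we may thus
suppose that $\kappa=\sum_{i=1}^m\theta_i\Un_{(0,c_i)}$ with $\theta_i,c_i>0$.

Let $E_{il}$ be independent standard exponential variables, and set
$\Gamma_{il}=E_{i1}+\dots+E_{il}$. The points
$\{c_ie^{-\Gamma_{il}/\theta_i},\,l\ge1\}$ form a Poisson process on $(0,c_i)$
with intensity $\theta_i\,dx/x$. Hence $Z$ is the limit in law of
$$Z_N\;=\;b\,+\,\sum_{i=1}^m\sum_{l=1}^N c_i\,e^{-\Gamma_{il}/\theta_i}.$$
Now $e^{-u}Z_N$ is a sum of exponentials of affine functions of $(u,E)$, so that
$\{e^{-u}Z_N\le1\}$ is a convex set in these variables. The vector $E$ has a
log-concave density, and Pr\'ekopa's theorem shows that $\pb[Z_N\le e^u]$ is
log-concave in $u$. This proves Step 3.

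The variable $Z$ of \eqref{Bochner} is of this type. One has $b=0$ and
$\kappa(x)=c\,x^{-\a/2}$ if $\a<2$, and $Z=1$ if $\a=2$.

\medskip

\noindent
{\bf Step 4.} Let $v_1,\dots,v_m$ be arbitrary vectors of $\rl^n$, and let
$G_1,\dots,G_m$ be independent standard Gaussian variables. Consider the
bounded function
\begin{equation}\label{J}
J(u,y)\;=\;\EE\Big[f\Big(\sum_{i=1}^m e^{u_i}G_iv_i,\,y\Big)\Big].
\end{equation}
It can be written as
$$\frac{e^{-\sum u_i}}{(2\pi)^{m/2}}\int_{\rl^m}f\Big(\sum_i x_iv_i,\,y\Big)
\exp\Big(-\frac12\sum_i e^{-2u_i}x_i^2\Big)\,dx,$$
so it is log-concave by Step 1, applied to the canonical basis of $\rl^m$. It
is also non-increasing in each $u_i$. Indeed, the function
$$z\;\mapsto\;\EE\Big[f\Big(zv_i+\sum_{j\ne i}e^{u_j}G_jv_j,\,y\Big)\Big]$$
is even, and it is log-concave by Pr\'ekopa's theorem, hence non-increasing in
$|z|$.

Let $Y_1,\dots,Y_m$ be positive variables, independent of each other and of the
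$G_i$, such that each $\log Y_i$ has a log-concave distribution function.
Applying Step 2 to $H(u,(t,y))=J(u-t,y)$, we find that
\begin{equation}\label{Mix}
(t,y)\;\mapsto\;\EE\Big[f\Big(\sum_{i=1}^m e^{-t_i}\,Y_iG_i\,v_i,\,y\Big)\Big]
\quad\mbox{is log-concave on $\rl^m\times\rl^k$.}
\end{equation}
By \eqref{Bochner} and Step 3, the products $Y_iG_i$ can be taken to be any
independent symmetric stable variables. Choosing for the $v_i$ the canonical
basis gives the last assertion of the Theorem.

If $\sigma=\sum c_i\delta_{v_i}$ has finite support, then $\mu$ is the law of
$\sum c_i^{1/\a}X_iv_i$, where the $X_i$ are independent copies of the variable
$X$ in \eqref{Bochner}. The first assertion then follows from \eqref{Mix} with
$t_1=\dots=t_m$. Finally, an arbitrary $\sigma$ is a weak limit of finitely
supported measures $\sigma_j$, and the corresponding stable laws converge
weakly to $\mu$ by \eqref{psi}. For a regular $f$ the functions \eqref{Fun}
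converge pointwise, and the proof is complete.
\qed

\begin{Rem}
For $H=\Un_{\{u_1+u_2\le y\}}$, Step 2 is, up to a change of sign, the
classical result of \cite{BMP} that increasing hazard rates are preserved by
convolution. The statement \eqref{Mix} extends the theorem of \cite{ENT} on
Gaussian mixtures, where $\log Y_i$ is assumed to have a log-concave density.
Some assumption on the $Y_i$ is necessary. If $Y$ takes the values $1$ and $r$
with equal probabilities, the values of $\pb[|YG|\le x]$ at
$x=r^{1/3},r^{2/3},r$ converge as $r\to\infty$ to $1/2$, to $1/2$ and to a
number larger than $1/2$. Hence (B) fails for the law of $YG$ when $r$ is large.
\end{Rem}

\section{Dilations and Minkowski sums}

In this section we deduce (B) and (BM) from the Theorem, and we then turn to the
second family of measures considered in \cite{ENT}. The first property is
\eqref{Main} with $K=L$. Since the dimension plays no role there, we state it
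for Banach spaces, where a Borel probability measure is called symmetric stable
if all its finite-dimensional continuous linear images are.

\begin{Cor}
Let $\mu$ be a symmetric stable measure on a separable Banach space. Then
\eqref{Main} holds, and $t\mapsto\mu(e^tC)$ is log-concave for every closed
symmetric convex set $C$. For a product of symmetric stable laws on $\rl^n$,
the function
$$(t_1,\dots,t_n)\;\mapsto\;\mu\big({\rm diag}(e^{t_1},\dots,e^{t_n})\,C\big)$$
is log-concave on $\rl^n$.
\end{Cor}

\noindent
{\em Proof}: The last claim is the Theorem with $f=\Un_C$. For the first one,
choose a sequence of continuous linear forms separating the points, and let
$p_N$ be the map to $\rl^N$ given by the first $N$ of them. If $M$ is compact,
the sets $p_N^{-1}(p_NM)$ decrease to $M$. Hence \eqref{Main} follows from the
same inequality for the image of $\mu$ under $p_N$ and the sets $p_NK$ and
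$p_NL$.

Now fix $s$ and $t$. The measure $\mu$ is inner regular, and the closed convex
hull of a compact set is compact. So there is a compact symmetric convex set
$K\subset C$ such that $\mu(e^sK)$ and $\mu(e^tK)$ are arbitrarily close to
$\mu(e^sC)$ and $\mu(e^tC)$. It remains to apply \eqref{Main} with $K=L$.
\qed

\medskip

The passage to (BM) rests on a choice of weights, a device also used in
\cite{LMNZ}.

\begin{Cor}\label{CBM}
Every symmetric stable measure on $\rl^n$ satisfies {\rm (BM)}.
\end{Cor}

\noindent
{\em Proof}: We first check that, for every compact set $M$ and every $c\ge1$,
\begin{equation}\label{Scal}
\mu(cM)\;\le\;c^n\mu(M).
\end{equation}
The inequality $\int h(x/c)\,\mu(dx)\le c^n\int h\,d\mu$, for $h\ge0$ bounded
and continuous, holds when $\mu$ is a centred Gaussian measure. Indeed, such a
measure has a density on a subspace of dimension at most $n$, and this density
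decreases along rays. The inequality is preserved by mixtures and weak limits,
so it holds for all symmetric stable measures by the construction of Step 4.
Letting $h$ decrease to $\Un_M$ gives \eqref{Scal}.

Let $q\in(0,1)$, $a=\mu(K)^{1/n}$ and $b=\mu(L)^{1/n}$. If $a=0$, then (BM)
follows from $K_q\supset qL$ and \eqref{Scal}, and the case $b=0$ is similar.
Otherwise, set
$$d\;=\;(1-q)a+qb,\qquad p\;=\;\frac{qb}{d},\qquad g\;=\;a^{1-p}b^p.$$
Then $K_q/d=(1-p)K/a+pL/b$. Applying \eqref{Main} to the sets $K/a$ and $L/b$,
with the weight $p$ and the dilations $e^s=a$ and $e^t=b$, we get
$$\mu\Big(\frac gd\,K_q\Big)\;\ge\;\mu(K)^{1-p}\mu(L)^p\;=\;g^n.$$
By the arithmetic-geometric inequality, $1/d=(1-p)/a+p/b\ge1/g$. We can thus
use \eqref{Scal} with $c=g/d$, which yields $\mu(K_q)\ge d^n$.
\qed

\begin{Rem}
Suppose that the support of $\sigma$ spans $\rl^n$. Then $\mu$ has a continuous
density which is positive at the origin. Taking for $K$ and $L$ two small balls
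with radii $\eps$ and $2\eps$ shows that $1/n$ cannot be replaced by a larger
exponent.
\end{Rem}

The same three ingredients apply when $e^{-\psi}$ is viewed as a density. The
stable factor then enters as an inverse variance instead of a variance.

\begin{Prop}\label{Dual}
Let $0<\a\le2$. If $v_1,\dots,v_m$ span $\rl^n$ and $f$ is admissible, then
\begin{equation}\label{N}
(t,y)\;\mapsto\;\int_{\rl^n}f(x,y)\,
\exp\Big(-\sum_{i=1}^m e^{\a t_i}|\sca{x}{v_i}|^\a\Big)\,dx
\end{equation}
is log-concave on $\rl^m\times\rl^k$. If the support of $\sigma$ spans $\rl^n$,
then the measure $\nu(dx)=e^{-\psi(x)}dx$ satisfies \eqref{Main}, {\rm (B)} and
{\rm (BM)}.
\end{Prop}

\noindent
{\em Proof}: By monotone convergence we may replace $f$ by
$f(x,y)e^{-\eps|x|^2}$. The function $I$ of Step 1 is then bounded, and it is
obviously non-increasing in each $u_i$. Let $Z_1,\dots,Z_m$ be independent
copies of the variable $Z$ in \eqref{Bochner}, and put $U_i=\log(2Z_i)$. By the
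formula for the Laplace transform of $Z$, the function \eqref{N} equals
$\EE[I(U+2t,y)]$. It is log-concave by Steps 1, 2 and 3.

When $\sigma$ has finite support, it follows that
$$\int f(e^{-t}x,y)\,\nu(dx)\;=\;e^{nt}\int f(x,y)\,e^{-e^{\a t}\psi(x)}\,dx$$
is log-concave on $\rl\times\rl^k$. For a general $\sigma$, we keep the factor
$e^{-\eps|x|^2}$, approximate $\sigma$ weakly by finitely supported measures
whose supports span $\rl^n$, use dominated convergence, and then let
$\eps\to0$. This gives \eqref{Main} and (B) for $\nu$. Finally, $\nu$ satisfies
\eqref{Scal} because its density decreases along rays, and the proof of
Corollary \ref{CBM} applies without change.
\qed

\begin{Rem}
Taking the canonical basis in \eqref{N} gives the (B) inequality for the density
$\exp(-\sum|x_i|^\a)$ and all diagonal dilations, in the range $1<\a<2$ missing
from \cite{ENT}. Next, let $E$ be an $n$-dimensional subspace of $\rl^m$. Then
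$$\Vol_n\Big\{x\in E:\ \sum_i e^{\a t_i}|x_i|^\a\le1\Big\}\;=\;
\frac1{\Gamma(1+n/\a)}\int_E\exp\Big(-\sum_i e^{\a t_i}|x_i|^\a\Big)dx$$
is log-concave in $t\in\rl^m$ for every $\a\le2$. For $\a=1$ this is the theorem
of Nayar and Tkocz \cite{NT} on sections of the cross-polytope. Unlike $\mu$,
the measure $\nu$ is log-concave when $\a\ge1$. In that range, (B) and (BM) for
$\nu$ also follow from any proof of the logarithmic Brunn--Minkowski inequality,
through \cite{Sa,LMNZ}.
\end{Rem}

\section{Complements on exit times and the principal eigenvalue}

Let $\{X_t,\,t\ge0\}$ be the L\'evy process starting from zero such that $X_1$
has law $\mu$. In this section the support of $\sigma$ spans $\rl^n$, and $K$
and $L$ have non-empty interiors. Introduce the survival probability and the
heat content
$$P_K(t)=\pb[X_s\in K\ \ \forall s\le t],\qquad
Q_K(t)=\int_{\rl^n}\pb[x+X_s\in K\ \ \forall s\le t]\,dx.$$
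For Brownian motion, Brascamp and Lieb \cite{BL} derived the concavity
properties of such quantities from the log-concavity of the heat kernel. This
route is closed when $\a<2$ - see the discussion in \cite{BKM}. On the other
hand, the finite-dimensional marginals of $X$ are symmetric stable measures, and
the Theorem provides a substitute.

\begin{Prop}\label{Heat}
The functions $(r,q)\mapsto P_{K_q}(e^r)$ and $(r,q)\mapsto Q_{K_q}(e^r)$ are
log-concave on $\rl\times[0,1]$.
\end{Prop}

\noindent
{\em Proof}: Fix $N\ge1$. For $\xi=(\xi_1,\dots,\xi_{2^N})\in(\rl^n)^{2^N}$ and
$q\in[0,1]$, set $\xi_0=0$ and
$$f_N(\xi,q)\;=\;\Vol\{x\in\rl^n:\ x+\xi_j\in K_q\ \mbox{ for }\ 0\le j\le 2^N\}.$$
Put $f_N=0$ for $q\notin[0,1]$. This function is a marginal of the indicator of
a compact convex set, hence it is bounded, upper semicontinuous and log-concave.
It is even in $\xi$ because $K_q$ is symmetric, so it is admissible.

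The vector $\Xi_N=(X_{j2^{-N}})_{1\le j\le2^N}$ is a linear image of independent
symmetric $\a$-stable vectors, and is therefore symmetric $\a$-stable. By the
Theorem, $\EE[f_N(e^{r/\a}\,\Xi_N,q)]$ is log-concave in $(r,q)$. Since $X$ is
self-similar with index $1/\a$ and right-continuous, and since $K_q$ is closed,
this expectation decreases to $Q_{K_q}(e^r)$ as $N\to\infty$. The same argument
with $f_N(\xi,q)=\prod_j\Un_{K_q}(\xi_j)$ deals with $P_{K_q}(e^r)$.
\qed

\medskip

We now consider the principal Dirichlet eigenvalue of the generator of $X$ in
the interior $D$ of $K$. With a unitary Fourier transform, it is given by
$$\lambda_1(K)=\inf\big\{\mathcal E(u):\ u\in C_c^\infty(D),\ \|u\|_2=1\big\},
\qquad \mathcal E(u)=\int\psi(\xi)\,|\hat u(\xi)|^2d\xi.$$
For $\psi(\xi)=|\xi|^\a$, this is the first eigenvalue of $(-\Delta)^{\a/2}$
with zero exterior condition. When $\a=2$ the next inequality goes back to
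\cite{BL}, and it holds for all convex bodies. We do not know of an earlier
proof for any $\a<2$ in dimension $n\ge2$.

\begin{Cor}\label{Eig}
For every $\a\in(0,2]$, all symmetric convex bodies $K,L\subset\rl^n$ and every
$q\in[0,1]$,
$$\lambda_1(K_q)^{-1/\a}\;\ge\;(1-q)\,\lambda_1(K)^{-1/\a}\,+\,
q\,\lambda_1(L)^{-1/\a}.$$
\end{Cor}

\noindent
{\em Proof}: Let $T^D_t$ be the semigroup of $X$ killed on leaving $D$. It is
the positivity preserving self-adjoint semigroup on $L^2(D)$ associated with the
closure of $(\mathcal E,C_c^\infty(D))$ - see Section 4.4 in \cite{FOT}. For
every real $u\in C_c^\infty(D)$ with $\|u\|_2=1$, the spectral theorem and
Jensen's inequality give
$$\Vol(D)\,e^{-t\lambda_1(K)}\;\ge\;\sca{\Un}{T^D_t\Un}\;\ge\;
\frac{\sca{u}{T^D_tu}}{\|u\|_\infty^2}\;\ge\;
\frac{e^{-t\mathcal E(u)}}{\|u\|^2_\infty}.$$
Hence $-t^{-1}\log\sca{\Un}{T^D_t\Un}\to\lambda_1(K)$ as $t\to\infty$. For every
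$c>1$ we have $D\subset K\subset cD$, so that $Q_K(t)$ lies between
$\sca{\Un}{T^D_t\Un}$ and $\sca{\Un}{T^{cD}_t\Un}$. Moreover,
$\lambda_1(cK)=c^{-\a}\lambda_1(K)$. Letting $c\to1$, we obtain
$$\lambda_1(K)\;=\;-\lim_{t\to\infty}\frac{\log Q_K(t)}{t}.$$
This number is positive, because $Q_K(j)\le\Vol(K)\,\mu(2K)^j$ for every integer
$j\ge1$ and $\mu(2K)<1$.

Proposition \ref{Heat} at a fixed time now shows that $\lambda_1$ is convex
along Minkowski combinations of symmetric bodies. Set $a=\lambda_1(K)^{-1/\a}$,
$b=\lambda_1(L)^{-1/\a}$ and $d=(1-q)a+qb$. The bodies $K/a$ and $L/b$ both have
eigenvalue one, and $K_q/d$ is a convex combination of them. Therefore
$\lambda_1(K_q/d)\le1$, which means $\lambda_1(K_q)^{-1/\a}\ge d$.
\qed

\begin{Rem}
The function \eqref{J} remains log-concave and monotone when several of the
$u_i$ are set equal. Hence one variable $Y_i$ may multiply a whole Gaussian
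vector in \eqref{Mix}. By Step 3 and the above proof, $q\mapsto Q_{K_q}(t)$ is
thus also log-concave for a Brownian motion time-changed by an independent
self-decomposable subordinator. This covers the relativistic stable processes,
for which $\kappa(x)=c\,x^{-\a/2}e^{-Mx}$.
\end{Rem}

\section{Some remarks on geometric means}

For symmetric convex bodies $K$ and $L$ with support functions $h_K$ and $h_L$,
set
$$K^{1-q}L^q\;=\;\big\{x:\ |\sca{x}{w}|\le h_K(w)^{1-q}h_L(w)^q
\ \mbox{ for all }\ w\in S^{n-1}\big\}.$$
The logarithmic Brunn--Minkowski inequality of \cite{BLYZ} is the statement
\begin{equation}\label{LBM}
\Vol(K^{1-q}L^q)\;\ge\;\Vol(K)^{1-q}\,\Vol(L)^q.
\end{equation}
None of the preceding proofs depends on it. Since $K^{1-q}L^q\subset K_q$, the
analogue of \eqref{LBM} for $\mu$ would refine \eqref{Main}. Saroglou \cite{Sa}
showed that \eqref{LBM} passes from the Lebesgue measure to all even log-concave
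measures. The following conditional result shows that it passes to stable
measures as well.

\begin{Prop}
If \eqref{LBM} holds in every dimension, then every symmetric stable measure
$\mu$ on $\rl^n$ satisfies
$$\mu(K^{1-q}L^q)\;\ge\;\mu(K)^{1-q}\mu(L)^q.$$
\end{Prop}

\noindent
{\em Proof}: Given vectors $w_1,\dots,w_k$ and $s\in\rl^k$, write
$$C_s\;=\;\{x:\ |\sca{x}{w_j}|\le e^{s_j}\ \mbox{ for }\ 1\le j\le k\}.$$
If the $w_j$ span the ambient space, then
$C_s^{1-q}C_{s'}^q\subset C_{(1-q)s+qs'}$. So \eqref{LBM} implies, in any
dimension, that the volume of such a polytope is log-concave in $s$.

Now take arbitrary $w_1,\dots,w_k$ and $v_1,\dots,v_m$ in $\rl^n$. Let $V_{il}$
be independent and uniform on $[-1,1]$, and set
$$J_N(u,s)\;=\;\pb\Big[\sqrt{3/N}\,\sum_{i=1}^m\sum_{l=1}^N
e^{u_i}V_{il}\,v_i\in C_s\Big].$$
This is $\prod_i(2e^{u_i})^{-N}$ times the volume of the polytope
$$\Big\{x\in\rl^{mN}:\ |x_{il}|\le e^{u_i}\ \mbox{ for all }i,l,\quad
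\sqrt{3/N}\,\sum_{i,l}x_{il}v_i\in C_s\Big\},$$
so $J_N$ is log-concave in $(u,s)$.

The boundary of $C_s$ lies in finitely many hyperplanes avoiding the origin. It
is negligible for every symmetric stable measure, Gaussian or not, because the
one-dimensional projections of such a measure are either $\delta_0$ or
absolutely continuous. By the central limit theorem, $J_N(u,s)$ converges to
$J(u,s)=\pb[\sum e^{u_i}G_iv_i\in C_s]$. This function is therefore log-concave,
and it is non-increasing in each $u_i$ by Step 4.

Steps 2 and 3 and the identity \eqref{Bochner} now show that $s\mapsto\mu(C_s)$
is log-concave when $\sigma$ has finite support. The same holds for every
$\sigma$ by weak convergence. To finish, let $(w_j)$ be a dense sequence in
$S^{n-1}$, take $e^{s_j}=h_K(w_j)$ and $e^{s'_j}=h_L(w_j)$, and let
$k\to\infty$.
\qed

\begin{Frem}
When $\a<2$, the symmetry of the sets cannot be removed from \eqref{Main}.
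Already on the line, $x\mapsto\mu([x-1,x+1])$ decays like a power and is not
log-concave. This example says nothing against Corollary \ref{Eig}, which is
invariant under translations. Our proof, however, uses symmetry both for the
centring in Step 1 and for the monotonicity in Step 4. We have not been able to
decide whether the eigenvalue inequality holds for arbitrary convex bodies, and
we have not studied its cases of equality.
\end{Frem}

\end{document}
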